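\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb,amscd}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\OO}{{\cal O}}
\newcommand{\rk}{\mathop{\rm rk}}
\newcommand{\Supp}{\mathop{\rm Supp}}
\newcommand{\Cl}{\mathop{\rm Cl}}
\newcommand{\ord}{\mathop{\rm ord}\nolimits}
\newcommand{\sect}[1]{\vspace{0.4cm}{\bf #1}}
\newcommand{\st}[1]{\vspace{0.15cm}{\bf #1}}

\begin{document}

\begin{center}
\large \bf Birational superrigidity of Fano hypersurfaces\\
after stabilization
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}\vspace{0.3cm}

\begin{quote}\small
For a Zariski general hypersurface $X\subset\PP^{n+1}$ of degree
$n+1$, where $n$ is large with respect to $k$, we describe the Mori
fibre spaces birational to $X\times\PP^k$. It follows that this
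product is non-rational, that its function field determines that of
$X$, and that each of its birational self-maps descends to an
automorphism of $X$.

Bibliography: 26 titles.
\end{quote}

\sect{1. Statement of the result.} Let $X=\{F=0\}\subset\PP^{n+1}$ be
a non-singular complex hypersurface of degree $d=n+1$. The class of a
hyperplane section and its pull backs are denoted by $H$, so that
$K_X=-H$. Throughout, $X$ is generic in the sense of Sec.~2. This
holds on a non-empty Zariski open set of hypersurfaces, which does
not depend on the number $k$ below. Mori fibre spaces are projective,
$\QQ$-factorial and terminal.

\st{Theorem.} {\it For every $k\geqslant 0$ there is a number
$n_0(k)$ with the following property. Let $n\geqslant n_0(k)$, let
$f\colon W\to X$ be a surjective morphism of projective varieties
whose general fibre is rationally connected of dimension at most $k$,
and let $\beta\colon V\to Z$ be a Mori fibre space birational to $W$.
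Then one of the following holds:

{\rm (i)} the rational map $f\colon V\dashrightarrow X$ factors
through $\beta$;

{\rm (ii)} $f$ maps the general fibre of $\beta$ isomorphically onto
$X$, so that the map $(f,\beta)\colon V\dashrightarrow X\times Z$ is
birational.}

\st{Corollary.} {\it Let $k\geqslant 1$ and $n\geqslant n_0(k)$.

{\rm (i)} The variety $X\times\PP^k$ is not birational to any terminal
$\QQ$-factorial Fano variety of Picard number one. In particular, it
is non-rational.

{\rm (ii)} If $X\times\PP^k$ is birational to $Y\times\PP^l$, where
$l\geqslant k$ and $Y$ is any variety, then $l=k$ and $Y$ is
birational to $X$.

{\rm (iii)} $\mathop{\rm Bir}(X\times\PP^k)=
\mathop{\rm Bir}(\PP^k_{\CC(X)})\rtimes\mathop{\rm Aut}X$.}

\st{Remark 1.} (i) For $k=0$ the theorem expresses the birational
superrigidity of $X$, which is known for all non-singular
hypersurfaces of index one and dimension at least 3
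\cite{IM,P98,dF}. Local estimates such as the $4n^2$-inequality of
\cite{P17} serve to extend this property to singular varieties. Here
we extend it to varieties stably birational to $X$. For
$W=X\times\PP^1$ a description of the fibrations and self-maps was
announced by Pukhlikov \cite[Sec.~0.6]{P05}; we know of no published
proof. For $k\geqslant 2$ we know of no earlier result of this kind
for hypersurfaces.

(ii) A {\it very} general $X$ is not stably rational \cite{To}, and
this is now known for very general hypersurfaces of every degree at
least 5 \cite{Ho}. The specialization method leaves out a countable
union of subvarieties of the parameter space, and it does not
describe fibrations or self-maps. To our knowledge, the
non-rationality in part (i) of the corollary is new on a Zariski open
set, and parts (ii) and (iii) are new even for very general $X$. For
comparison, the product of any non-singular cubic threefold with
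$\PP^1$ is non-rational \cite{GX}, while some of these cubics are
stably rational \cite{TZ}.

(iii) The number $n_0(k)$ is not made explicit. As it depends on $k$,
we do not prove that a fixed generic $X$ is stably non-rational.

\sect{2. Generic hypersurfaces.} We write $a(E,Y,D)$ for the {\it log}
discrepancy of a prime divisor $E$ over $Y$, and set
$a(E,Y)=a(E,Y,0)$.

\st{Definition 1.} The hypersurface $X$ is {\it generic} if

(G1) for every effective $\QQ$-divisor $D\sim_\QQ H$ and every
exceptional divisor $E$ over $X$ we have $a(E,X,D)\geqslant 1$;

(G2) on the section of $X$ by a general $\PP^3$, every irreducible
curve $\Gamma$ of degree at most $d^2$ and geometric genus $g$
satisfies $2g-2\geqslant(d-5)\deg\Gamma$.\vspace{0.1cm}

For $d\geqslant 6$ condition (G1) holds on a non-empty open set by
\cite[Theorem 2]{P05}. By Clemens \cite{Cl} the inequality of (G2)
holds for all curves on a very general surface of degree $d$. The
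surfaces on which it fails in degree at most $d^2$ form a
constructible set, so (G2) also holds on a non-empty open set.

A very general surface section $S\subset X$ has
$\mathop{\rm Pic}S=\ZZ H$ by the Noether--Lefschetz theorem. Every
irreducible curve $\Gamma\in|jH|$ on $S$ satisfies
\begin{equation}\label{cond}
(K_S+\Gamma)\cdot\Gamma-(2g-2)\leqslant 2j\,(H\cdot\Gamma).
\end{equation}
For $j\leqslant d$ this follows from (G2), and for $j>d$ from
$g\geqslant 0$.

Recall that $X$ is covered by conics. By $C$ we denote a general
member of a family of free conics, and for a morphism $W\to X$ we set
$W_C=W\times_XC$. The evaluation map of the family is smooth. Hence
restriction to $W_C$ preserves non-singularity, normality and normal
crossings, as well as the codimensions and log discrepancies of any
finite collection of subsets and divisors given in advance. Since
$K_X\cdot C=\deg K_C$, we have $K_{W_C}=K_W|_{W_C}$.

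\sect{3. Start of the proof.} The plan is as follows. Two Mori fibre
spaces are connected by a chain of fibrations whose fibres are of Fano
type. We show that every such fibre is either mapped to a point of $X$
or has a Cox ring which lifts from $X$ to the ambient space
$\PP^{n+1}$. The lifting is produced by a generation theorem for
direct images, with a twist that does not depend on $n$ (Secs.~4
and~5). It allows us to define the fibre by forms of bounded degree
(Secs.~6 and~7). Inversion of adjunction for the equation $F$ then
controls the map to $X$ (Sec.~8), and this carries the property along
the chain (Sec.~9).

The principle that objects of bounded complexity simplify in high
dimension goes back to the Babylonian tower theorems \cite{BV}. Our
use of small subalgebras is modelled on \cite{ESS}.

A {\it contraction} is a surjective morphism of normal projective
varieties with connected fibres. A {\it birational contraction} is a
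birational map whose inverse contracts no divisors. Let
$0<\varepsilon\leqslant\frac12$. A contraction $Y\to Z$ is an
{\it $\varepsilon$-Fano fibration} if there is a big effective
$\QQ$-divisor $D$ such that $(Y,D)$ is $\varepsilon$-log canonical and
$K_Y+D\sim_\QQ0$ over $Z$. If $Z$ is a point, $Y$ is of
{\it $\varepsilon$-Fano type}. The latter property is preserved by
birational contractions, by passing to the general fibre of a
contraction, and by extracting divisors with $a(E,Y)\leqslant 1$.
After halving $\varepsilon$, we may assume that $D$ contains a general
ample $\QQ$-divisor with a small coefficient. We use \cite{BCHM}
freely.

The word {\it bounded} means bounded in terms of the fixed parameters
of the statement, independently of $n$ and $X$. The letter $c$ denotes
bounded constants, and $n$ is always large with respect to them. We
need the following known facts.\vspace{0.1cm}

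(A) \cite{Am} Let $(Y,D)$ be klt with $K_Y+D\sim_\QQ0$, let $Y\to Z$
be a contraction, and suppose that $\ord_E$ restricts to a positive
multiple of $\ord_{E'}$ on $\CC(Z)$. Then there is a klt pair
$(Z,D_Z)$ with $K_Z+D_Z\sim_\QQ0$ and
$a(E',Z,D_Z)\leqslant a(E,Y,D)$.

(B) \cite[Theorem 1.1]{B3} Suppose that an $\varepsilon$-Fano
fibration $Y\to Z$ factors through a contraction $Y\to Z'$ with
$\dim Y-\dim Z'\leqslant k$. Then $Z'\to Z$ is a $\delta$-Fano
fibration, where $\delta=\delta(k,\varepsilon)>0$. (The cited theorem
gives a generalized pair on $Z'$. As $D$ is big, we may add a small
ample divisor to its nef part and obtain an ordinary boundary.)

(C) \cite{B1}, \cite[Theorems 1.2--1.4]{B2} Varieties $Y$ of
$\varepsilon$-Fano type and bounded dimension form a bounded family.
If $K_Y$ is $\QQ$-Cartier and $D$ is as above, then $(Y,(1+t)D)$ is
klt for some $t>0$ bounded away from zero. If $g\colon Y\to Z$ is a
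contraction and $A$ is a general very ample divisor of bounded degree
on $Z$, then the pair $(Y,g^*A)$ is log bounded.

(D) \cite{Vi,DM} Let $f\colon W\to Z$ be a contraction of non-singular
varieties, $(W,\Theta)$ a klt pair and
$L\sim_\QQ m(K_{W/Z}+\Theta)$ an integral divisor. Then $f_*\OO(L)$ is
weakly positive.\vspace{0.1cm}

Below, $Y$ is a variety of Fano type with a dominant rational map
$f\colon Y\dashrightarrow X$ whose general fibre is irreducible.

\st{Definition 2.} The variety $Y$ is {\it standard} if on each of its
small $\QQ$-factorializations $Y_1$

(S1) the indeterminacy locus of $f$ has codimension at least $n+1$;

(S2) every exceptional divisor $E$ of the normalized graph
$Y_2\to Y_1$ of $f$ satisfies $a(E,Y_1)\leqslant 1$.\vspace{0.1cm}

For example, $X$ is standard. If $Y$ is $\QQ$-factorial, choose Weil
divisors $L_1,\dots,L_r$ generating $\Cl Y$, where $L_1=H$ belongs to
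the mobile system defining $f$, and set
$$
{\cal A}(Y)=\bigoplus_{m\in\ZZ^r}H^0(Y,m_1L_1+\dots+m_rL_r).
$$
This is an algebra over $R=\CC[z]/(F)$, where
$z=(z_0,\dots,z_{n+1})$. It is finitely generated and factorial
\cite{ADHL}, and its spectrum is klt \cite{GOST}, hence Gorenstein.

\st{Definition 3.} The variety $Y$ is {\it liftable} if, for some
choice of the $L_i$, we have ${\cal A}(Y)=\widetilde{\cal A}/(F)$,
where $\widetilde{\cal A}$ is a finitely generated $\ZZ^r$-graded
$\CC[z]$-algebra in which $F$ is not a zero divisor.\vspace{0.1cm}

A birational contraction of $\QQ$-factorial varieties inverts one
homogeneous element of ${\cal A}(Y)$. Therefore it preserves
liftability.

\sect{4. Direct images on a surface section.} Degrees and slopes are
normalized so that $\OO(H)$ has degree 1. This section and the next
one prove the following claim.

\st{Proposition 1.} {\it Fix $m,\rho\geqslant 1$ and $e\geqslant 0$.
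Let $f\colon W\to X$ be a contraction with $W$ non-singular,
$(W,\Theta)$ a klt pair with $\Theta$ big, and
$L\sim_\QQ m(K_{W/X}+\Theta)$ an integral divisor. Assume that
${\cal V}=(f_*\OO(L))^{**}$ has rank $\rho$ and degree $e$. Then for a
bounded $b$ the sheaf ${\cal V}(b)$ is globally generated outside a
subset of codimension two.}\vspace{0.1cm}

Let $S\subset X$ be a very general surface section. By (D), the vector
bundle ${\cal E}={\cal V}|_S$ is weakly positive. Multiplier ideals
are denoted by ${\cal J}$, see \cite{Laz}.

\st{Lemma 1.} {\it Let $\varphi\colon P\to S$ be a surjective morphism
from a non-singular projective variety, $N$ a divisor and $G$ an
effective $\QQ$-divisor such that $N+\gamma H-G$ is ample, where
$\gamma\in\QQ$. Set
${\cal U}=\varphi_*(\OO(K_{P/S}+N)\otimes{\cal J}(G))$. Then
$\deg{\cal U}\geqslant-\gamma\rk{\cal U}$. If
$\nu\colon\widetilde\Gamma\to\Gamma$ is the normalization of an
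irreducible curve $\Gamma\in|jH|$, then every non-zero locally free
quotient of $\nu^*{\cal U}$ has slope at least $-\gamma-2j$.}

\st{Proof.} Passing to a log resolution, we may assume that
${\cal U}=\varphi_*\OO(K_{P/S}+N)$ and $N+\gamma H\sim_\QQ B+A$. Here
$A$ is ample, $\lfloor B\rfloor=0$ and $B+\varphi^*\Gamma$ has simple
normal crossings. Over a non-singular curve such a direct image has
all slopes at least $-\gamma$, by the semipositivity theorem
\cite{Vi}. Restriction to a general hyperplane section gives the first
claim.

For $0\leqslant\lambda\leqslant 1$ set
$N_\lambda=N-\lfloor B-\lambda\varphi^*\Gamma\rfloor$. Then $N_0=N$,
$N_1=N+\varphi^*\Gamma$ and
$$
N_\lambda+\gamma H\sim_\QQ\{B-\lambda\varphi^*\Gamma\}
+\lambda\varphi^*\Gamma+A.
$$
After a small perturbation of $B$ and $A$, each jump replaces
$N_\lambda$ by $N_\lambda+E$ for a single prime divisor $E$, which is
not a component of the fractional part. We have
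$R^1\varphi_*\OO(K_P+N_\lambda)=0$. Hence
${\cal U}(K_S+\Gamma)/{\cal U}(K_S)$ is filtered by the sheaves
$\varphi_*\OO_E(K_E+N_\lambda)$. Each of them either has finite length
or is of the form $\nu_*(\omega_{\widetilde\Gamma}\otimes{\cal G})$,
where all slopes of ${\cal G}$ are at least $-\gamma$, again by
semipositivity. So the locally free quotients of
$\nu^*{\cal U}(K_S+\Gamma)$ have slopes at least
$(2g-2)/(H\cdot\Gamma)-\gamma$. Now apply (\ref{cond}). Q.E.D.

\st{Lemma 2.} {\it The bundle ${\cal E}(b_0)$ is nef for a bounded
$b_0$.}

\st{Proof.} We may assume $\rho\geqslant 2$. Let $\Gamma\in|jH|$ be an
irreducible curve and $-w$ the minimal Harder--Narasimhan slope of
$\nu^*{\cal E}$. We have to bound $w$ from above, so assume $w>0$.

{\it Curves of large degree.} Let $\xi$ be the tautological class on
$P=\PP({\cal E})$ and $s$ a positive multiple of $2\rho$. By weak
positivity there is an effective $G$, with trivial multiplier ideal
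over the generic point of $S$, such that $(s+\rho)(\xi+H)-G$ is ample.
Apply Lemma~1 with $N=(s+\rho)\xi$ and $\gamma=s+\rho$. We get a
subsheaf
$$
{\cal U}\subset{\cal E}_s=
\mathop{\rm Sym}\nolimits^s{\cal E}\otimes\det{\cal E}
$$
of full rank $r$. The quotient has degree at most $r(s+\rho)(e+1)$, so
its length at the generic point of $\Gamma$ is at most
$r(s+\rho)(e+1)/j$.

All slopes of $\nu^*{\cal E}$ are at most $e+(\rho-1)w$. Consider the
monomials of degree $s$ in which the variable of slope $-w$ has
exponent at least $s-s/(2\rho)$. They show that $\nu^*{\cal E}_s$ has
a quotient of rank at least $r(2\rho)^{-\rho}$, all of whose slopes
are at most $se-sw/2$. If
\begin{equation}\label{sj}
(s+\rho)(e+1)(2\rho)^\rho<j,
\end{equation}
then $\nu^*{\cal U}$ maps non-trivially to this quotient, and Lemma~1
gives
$$
-(s+\rho)-2j\leqslant se-sw/2.
$$
There is a bounded $j_0$ such that for $j\geqslant j_0$ we can satisfy
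(\ref{sj}) with $j/s$ bounded. Thus $w\leqslant c$ for
$j\geqslant j_0$.

{\it Curves of small degree.} We use the bootstrapping argument of
Viehweg and Popa--Schnell \cite{Vi,PS}. Let $\varphi\colon P\to S$ be
the restriction of $f$, and let $b>0$ be a rational number such that
${\cal E}$ twisted by $bH$ is ample. Choose an effective divisor $G_0$
lying over a finite set with $\varphi_*\OO(L+G_0)={\cal E}$. Let
${\mathfrak b}$ be the relative base ideal of $L+G_0$. On the blow up
of ${\mathfrak b}$, the moving part of $L+G_0+bH$ is semiample. The
fixed part together with a general $\QQ$-member of the moving part
gives $G_1\sim_\QQ L+G_0+bH$. Write $\Theta|_P\sim_\QQ\Theta'+A$ with
$A$ ample and $(P,\Theta')$ klt. Apply Lemma~1 with
$$
N=L+G_0-K_{P/S},\quad
G=\Theta'+\tfrac1mG_0+\left(1-\tfrac1m\right)G_1,\quad
\gamma=\left(1-\tfrac1m\right)b.
$$
Outside $G_0$ we have ${\cal J}(G)\supset{\mathfrak b}$. So
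${\cal U}={\cal E}$ outside a finite set, and
$w\leqslant(1-\frac1m)b+2j_0$ for $j<j_0$.

It follows that a positive nef threshold $b$ of ${\cal E}$ satisfies
$b\leqslant\max(c,(1-\frac1m)b+2j_0)$, so it is bounded. Q.E.D.
\vspace{0.1cm}

A nef bundle on a surface satisfies $c_2\leqslant c_1^2$. Therefore
\begin{equation}\label{kappa}
\kappa:=2\,{\rm ch}_2({\cal E})/d\geqslant-c.
\end{equation}

\sect{5. Generation in codimension one.} On projective space the
required sections are easy to find.

\st{Lemma 3.} {\it If ${\cal Q}$ is a weakly positive torsion free
sheaf of degree $u$ on $\PP^n$, then ${\cal Q}^{**}(u)$ is generically
generated by global sections.}

\st{Proof.} Carry out the first construction in the proof of Lemma~2,
with $s=1$, on a resolution $P$ of the main component of
$\PP({\cal Q})$. Adding exceptional divisors to $N$ if necessary, we
can arrange that $N+\frac12H-G$ is nef and big. The direct image
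${\cal U}$ of $\OO(K_P+N)\otimes{\cal J}(G)$ is a subsheaf of full
rank in ${\cal Q}^{**}(u-n-1)$. By Nadel vanishing,
$H^i({\cal U}(j))=0$ for $i,j\geqslant 1$. So ${\cal U}(n+1)$ is
0-regular and hence globally generated. Q.E.D.

\st{Proof of Proposition 1.} Fix a prime divisor $\Delta\subset X$. We
show that ${\cal V}(b)$ is generated at its generic point, with $b$
independent of $\Delta$.

Let $\pi\colon X\to\PP^n$ be a general projection, so that $F$ is
monic in the remaining coordinate $y$. Let $q\colon\widehat X\to\PP^n$
parametrize the orderings $y_0,\dots,y_{d-1}$ of the roots of $F$.
This is a complete intersection, finite and flat over $\PP^n$. The
general branch point of $\pi$ is simple, so $\widehat X$ is regular in
codimension one, and hence normal and irreducible. The root $y_i$
defines a finite flat map $p_i\colon\widehat X\to X$, and $p_{i*}\OO$
is a sum of sheaves $\OO(-a)$ with $a\geqslant 0$. The divisors
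$p_i^*\Delta$ are reduced, have normalized degree at least 1 and have
no common components. The hypersurface $\pi(\Delta)$ has degree at
least $d$.

Set ${\cal M}=\pi_*{\cal V}$ and filter its pull back by the
subsheaves
$$
{\cal F}^i=(y-y_0)\cdots(y-y_{i-1})\,q^*{\cal M},\qquad
{\cal F}^i/{\cal F}^{i+1}=p_i^*{\cal V}(-i).
$$

{\it Step 1: this filtration is almost opposite to the
Harder--Narasimhan filtration.} Let $\nu_1,\dots,\nu_\rho\in[0,e]$ be
the Harder--Narasimhan slopes of ${\cal V}$, and let $\mu_l$ be those
of ${\cal M}$, counted with multiplicities. Let
${\cal M}_t\subset{\cal M}$ be the Harder--Narasimhan piece with
slopes at least $-t$. Set
$\theta_t({\cal G})=\deg{\cal G}+t\rk{\cal G}$. Every subsheaf
${\cal G}_i\subset p_i^*{\cal V}(-i)$ satisfies
\begin{equation}\label{theta}
\theta_t({\cal G}_i)\leqslant\sum\nolimits_a(\nu_a-i+t)_+.
\end{equation}
Applying this to the graded pieces of $q^*{\cal M}_t$, we get
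$$
\psi(t):=\sum\nolimits_{a,i}(\nu_a-i+t)_+
-\sum\nolimits_l(\mu_l+t)_+\geqslant 0,
$$
and $\psi(t)$ is the sum of the defects in (\ref{theta}). Bogomolov's
inequality for the semistable factors of ${\cal M}$ gives
$$
\sum\mu_l^2\geqslant 2\,{\rm ch}_2({\cal M})=
\sum_{i=0}^{d-1}(\kappa-2ei+\rho i^2).
$$
As $\sum\mu_l=\sum(\nu_a-i)$, we obtain from (\ref{kappa})
$$
2\int_{\mathbb R}\psi(t)\,dt=\sum(\nu_a-i)^2-\sum\mu_l^2
\leqslant d\,(e^2-\kappa)\leqslant cd.
$$
So for a bounded $c_0$ we have $\psi(t)\leqslant c_0$ outside a set of
measure $d/12$. Call such $t$ {\it good}, and set $c_1=c_0+e+1$.

For good $t$, the $i$-th graded piece of $q^*{\cal M}_t$ has full rank
if $i\leqslant t-c_1$ and is zero if $i\geqslant t+c_1$. Otherwise its
defect would exceed $c_0$. Consider the maps
$$
\alpha^i_t\colon q^*{\cal M}_t\to q^*{\cal M}/{\cal F}^i.
$$
They are generically surjective for $i\leqslant t-c_1$ and injective
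for $i\geqslant t+c_1$. In both cases the divisor of the torsion of
the cokernel has degree at most $c_0$. In the second case this follows
by applying (\ref{theta}) to the saturation of the image.

{\it Step 2: a subquotient with sections.} Choose good numbers $t'$
and $t''=t'+2c_1+3$ in $[d/3,2d/3]$, and an integer $s$ with
$t'+c_1\leqslant s\leqslant t''-c_1-1$. Set
$$
{\cal Q}={\cal M}_{t''}/{\cal M}_{t'},\qquad
{\cal K}_i=\ker\alpha^i_{t''}.
$$
The sheaf ${\cal Q}(s)$ has bounded rank and bounded slopes. For
$t'-c_1-1\leqslant i\leqslant s$ the rank of ${\cal K}_i$ is bounded
and
\begin{equation}\label{det}
\det({\cal K}_i(i))=\OO(u_iH+Z_i),\qquad u_i\geqslant-c,
\end{equation}
where $Z_i\geqslant 0$ is the divisor of the cokernel of
$\alpha^i_{t''}$. The bound on $u_i$ holds because
$\deg Z_i\leqslant c_0$ and every graded piece of ${\cal K}_i$ has
$\theta_{t''}\geqslant-c_0$.

Take $i=\lfloor t'-c_1\rfloor$. Evaluation at the roots $y_l$,
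$i\leqslant l<t''+c_1$, embeds ${\cal K}_i(i)$ into
$\bigoplus p_l^*{\cal V}$. We use repeatedly the identity
\begin{equation}\label{wedge}
{\cal G}=\Lambda^{\rk{\cal G}-1}{\cal G}^*\otimes\det{\cal G},
\end{equation}
valid in codimension one. It shows that ${\cal V}^*(e)$ is weakly
positive. Hence so is $({\cal K}_i(i))^*(e)$, and by (\ref{det}) and
(\ref{wedge}) so is ${\cal K}_i(i+c)$. The map
${\cal K}_i\to q^*{\cal Q}$ is generically surjective, because
$\alpha^i_{t'}$ is. Weak positivity descends under finite maps, so
${\cal Q}(s+c)$ is weakly positive. By (\ref{wedge}) and Lemma~3, a
bounded twist of $({\cal Q}(s))^*$ is generically generated. The
divisor along which it is not generated has bounded degree, so it does
not contain $\pi(\Delta)$.

{\it Step 3: return to $X$.} The degeneracy divisor of
$\alpha^{s+1}_{t''}$ is symmetric in $y_0,\dots,y_s$, and that of
$\alpha^s_{t'}$ is symmetric in $y_s,\dots,y_{d-1}$. The components of
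$p_s^*\Delta$ lying in one of these two divisors therefore have total
degree at most
$$
\frac{c_0}{s+1}+\frac{c_0}{d-s}<1.
$$
Let $\widehat\Delta$ be a component lying in neither. At its generic
point ${\cal K}_s$ is a subbundle of $q^*{\cal Q}$, the map
${\cal K}_s(s)\to p_s^*{\cal V}$ is surjective, and $Z_s$ is zero. By
Step~2, a bounded twist of $({\cal K}_s(s))^*$ is generated at this
point. By (\ref{det}) and (\ref{wedge}), so is ${\cal K}_s(s+b)$ for a
bounded $b$, and hence so is $p_s^*{\cal V}(b)$. Finally,
$$
H^0(\widehat X,p_s^*{\cal V}(b))=\bigoplus H^0(X,{\cal V}(b-a)),
\qquad a\geqslant 0,
$$
so ${\cal V}(b)$ is generated at the generic point of $\Delta$. Q.E.D.

\sect{6. Restriction to a conic.} This section and the next one prove
the main step.

\st{Proposition 2.} {\it Let $T$ be of $\varepsilon$-Fano type,
$\dim T\leqslant n+k$, and let $T\to S$ be a contraction, possibly
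birational, onto a standard variety. Then every $\QQ$-factorial
variety obtained from $T$ by a birational contraction is liftable.}
\vspace{0.1cm}

We write $A\preceq B$ if $B-A$ is $\QQ$-linearly equivalent to an
effective divisor.

\st{Lemma 4.} {\it Let $Y$ be of $\varepsilon$-Fano type and bounded
dimension, and let $g\colon Y\to Z$ be a contraction. Then $Z$ has a
very ample divisor $A$ with $-K_Z\preceq A$ and
$g^*A\preceq c(-K_Y)$.}

\st{Proof.} By (B) and (C) we can choose $A\succeq-K_Z$ of bounded
degree, and then $(Y,g^*A)$ is log bounded. By (C) applied to the
anticanonical model, $|-mK_Y|$ is birational for a bounded $m$. Its
moving part $M$ on a resolution satisfies $M^{\dim Y}\geqslant 1$ and
$$
M^{\dim Y-1}\cdot g^*A\leqslant{\rm vol}(-mK_Y+g^*A)\leqslant c.
$$
By Siu's inequality \cite[Theorem 2.2.15]{Laz}, $cM-g^*A$ is big for a
larger bounded $c$. Q.E.D.\vspace{0.1cm}

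We begin the proof of Proposition~2. Let $S_1$ be a small
$\QQ$-factorialization of $S$ and $S_2\to S_1$ the normalized graph of
$f$. By (B) and (S2), $S_2$ is of $\delta$-Fano type. Choose the
boundary $D$ on $T$ so that it contains a general ample divisor with a
small coefficient. Take a log resolution $W$ of $(T,D)$ which maps to
$S_2$, and write the crepant pull back as
$$
K_W+D^+-D^-\sim_\QQ0,
$$
where $D^+$ and $D^-$ are effective without common components. We may
assume that $D^+$ is big and $(W,D^+)$ is terminal. Let $T^+\to T$ be
the $\QQ$-factorial extraction of all divisors with
$a(E,T,D)\leqslant 1$. It is of Fano type and is isomorphic in
codimension one to $W\setminus\Supp D^-$. It suffices to prove that
$T^+$ is liftable.

{\it No prime divisor $E\subset T^+$ is mapped into a subset of
codimension two in $X$.} Indeed, $-K_{T^+}$ is big, so there is a klt
boundary $D'\sim_\QQ-K_{T^+}$ containing $E$. Apply (A) to $T^+\to S$.
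The resulting boundary remains effective on $S_2$ by (S2), so we can
apply (A) to $S_2\to X$. If the claim failed, we would get an
exceptional divisor over $X$ of log discrepancy less than 1, contrary
to (G1).

Let $\Phi$ be the class of a fibre of $W_C\to C$, and also of its
transforms.

\st{Lemma 5.} {\it There is a birational contraction
$W_C\dashrightarrow Y$ onto a Fano variety such that $D^-$ is
contracted, the image $D_Y$ of $D^+$ gives an $\varepsilon$-log
canonical pair $(Y,D_Y)$, every prime divisor $E\subset W_C$ outside
$\Supp D^-$ has $a(E,Y)\leqslant 1$, and $\Phi\preceq c(-K_Y)$.}

\st{Proof.} Let $S_C$ be the normalization of the image of $W_C$ in
$S_1$. It has dimension $\dim S-n+1$. By (S1), outside a subset of
codimension two in $S_C$ the map $f$ is regular and $S_1\to S$ is an
isomorphism. Over this open set, $W_C$ maps birationally to the
restriction of $T$, and $D^-$ is exceptional for this map.

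Run the minimal model program for $K_{W_C}+D^+\sim_\QQ D^-$ over
$S_C$. It terminates with a model $Y_1$, because $D^+$ is big, and it
contracts only components of $D^-$. On $Y_1$ the divisor $D^-$ is nef
over $S_C$. By the negativity lemma it vanishes over our open set.
Being then supported over a subset of codimension two, it vanishes
altogether. So $Y_1$ is of $\varepsilon$-Fano type. Let $Y$ be its
anticanonical model. Only the bound on $\Phi$ remains to be checked.

The variety $(S_2)_C$ is of $\delta$-Fano type and is contracted onto
$C$. By Lemma~4 we have $\Phi\preceq c(-K)$ on it, and hence on its
birational image $S_C$. Lemma~4 for $Y_1\to S_C$ now gives
$\Phi\preceq c(-K_{Y_1})$, and we push this forward to $Y$. Q.E.D.
\vspace{0.1cm}

Since $\dim Y\leqslant k+1$, fact (C) gives bounded integers $m'$ and
$l\geqslant1/\varepsilon$ such that $-m'K_Y$ is very ample and
$(Y,(1+\frac2l)D_Y)$ is log canonical. Set $m=lm'$. For each component
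$E$ of $D^-$ write $a_E=a(E,T,D)>1$, and choose
$\gamma_E\in[\frac12,1)$ so that
$$
n_E=(m+m')(a_E-1)+m\gamma_E
$$
is an integer. Set
$$
N=\sum n_EE,\qquad L=-m'K_W+N,\qquad
\Theta=\left(1+\tfrac1l\right)D^++\sum\gamma_EE.
$$
Then $(W,\Theta)$ is klt, $\Theta$ is big and
$L\sim_\QQ m(K_W+\Theta)$. The components of $E|_{W_C}$ have log
discrepancy at most $(1+\frac l2)a_E$ over $Y$, and
$n_E\geqslant m'((1+\frac l2)a_E-1)$. Together with Lemma~5 this shows
that
\begin{equation}\label{incl}
H^0(Y,-m'K_Y)\subset H^0(W_C,L).
\end{equation}

Let ${\cal V}=(f_*\OO(L))^{**}$, of rank $\rho$. By (D), the sheaf
${\cal V}(m)$ is weakly positive, so it is nef on a very general $C$.
Hence
$$
\rho+2\deg{\cal V}(m)=h^0(C,{\cal V}(m))\leqslant
h^0(Y,-m'K_Y+2m\Phi)\leqslant c.
$$
By Proposition~1, ${\cal V}(b)$ is generated in codimension one for a
bounded $b$, and $\rho+1$ general sections suffice. By (\ref{incl})
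they define a birational map of $W$ onto a subvariety
$W'\subset X\times\PP^\rho$. The induced map
$Y\dashrightarrow C\times\PP^\rho$ is given by subsystems of $|\Phi|$
and $|-m'K_Y+2b\Phi|$, which have bounded degrees on the bounded
variety $Y$. So $W'_C$ has bounded degree. The same is true of the
union of those divisors on its normalization which are exceptional
over $Y$.

We need one more sub-boundary. Let $\sigma\colon W_1\to W$ be a log
resolution of $N$ and of the base ideal of $L$ relative to $X$, and
let ${\rm Fix}$ be the fixed part. Define $B$ by
$$
K_{W_1}+B=\sigma^*\left(K_W-\tfrac1{m'}N\right)
+\tfrac1{m'}{\rm Fix}.
$$
Over an open set $X^\circ\subset X$ with complement of codimension at
least two, $K_{W_1}+B$ is $\QQ$-linearly equivalent to a pull back
from $W'$. So $B$ has a crepant transform on every resolution of $W'$
over $X^\circ$. By (\ref{incl}), the restriction of $B$ to $(W_1)_C$
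is at most the crepant pull back of the zero boundary on $Y$. After
shrinking $X^\circ$ we therefore have:\vspace{0.1cm}

(a) all log discrepancies of $(W_1,B)$ over $X^\circ$ are positive;

(b) every prime divisor of $T^+$ has log discrepancy at most 1 for
$(W_1,B)$, since it is not a component of $N$.\vspace{0.1cm}

Call a prime divisor on the normalization of $W'$ {\it bad} if its
centre on $X$ has codimension at most one, and it either is not a
divisor on $T^+$ or has a non-zero coefficient in $B$. By Lemma~5 and
(\ref{incl}), the restriction of a bad divisor over $C$ is exceptional
over $Y$.

Consider the Chow form of the generic fibre of $W'\to X$, the Chow
form of the union of the images of the bad divisors in this fibre, and
the equation of the union of the divisors on $X$ which are centres of
bad divisors. Write the coefficients of each Chow form as forms on $X$
without a common factor. All the degrees involved are computed over
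$C$. Thus these data consist of {\it a bounded number of forms of
bounded degree in $z$}.

\sect{7. Lifting the Cox ring.} By the theorem of Ananyan and Hochster
\cite[Theorems A and B]{AH}, these forms lie in a polynomial subring
$R_0=\CC[h_1,\dots,h_s]\subset\CC[z]$ with the following properties.
The number $s$ and the degrees of the forms $h_i$ are bounded, and the
differentials $dh_i$ are independent outside a subset
$\Xi\subset{\mathbb A}^{n+2}$ of codimension at least $2s+10$. (The
codimension may depend on $s$, because the procedure of replacing a
form of small strength by its factors terminates after a bounded
number of steps for any threshold function.)

Let ${\bf X}\subset{\mathbb A}^{n+2}$ be the cone over $X$, and
consider the ${\mathbb G}_m$-equivariant map
$$
h\colon{\bf X}\to{\mathbb A}=\mathop{\rm Spec}R_0.
$$
Let ${\rm Cr}\subset{\bf X}$ be the locus where
$dF,dh_1,\dots,dh_s$ are dependent. On
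${\rm Cr}\setminus(\Xi\cup\{0\})$ we have $dF=\sum\lambda_idh_i$,
where the $\lambda_i$ are regular homogeneous functions of positive
degrees. They have no common zero, as $X$ is non-singular. Hence every
complete subvariety of the projectivization of this set has dimension
less than $s$, and $\dim{\rm Cr}\leqslant\max(\dim\Xi,0)+s$.

It follows that $h$ is faithfully flat. The projective closure of any
fibre is a complete intersection, regular in codimension three, with
an integral hyperplane section at infinity. By Grothendieck's theorem,
all fibres of $h$ are integral and factorial and have only constant
units. Set ${\bf X}_0={\bf X}\setminus{\rm Cr}$. The map
${\bf X}_0\to{\mathbb A}$ is smooth and surjective with integral
fibres.

The first Chow form defines a ${\mathbb G}_m$-invariant subvariety
${\cal W}\subset{\mathbb A}\times\PP^\rho$, and
${\cal W}\times_{\mathbb A}{\bf X}_0$ is the pull back of $W'$ to
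${\bf X}_0$. Choose a proper invariant closed subset of ${\cal W}$
containing the singular locus, the non-flat locus over ${\mathbb A}$
and the subsets defined by the other forms. Take an equivariant log
resolution $\widetilde{\cal W}$, isomorphic outside this subset, and
let $\Sigma$ be the normal crossing divisor over it. Then
$$
\widetilde W=
(\widetilde{\cal W}\times_{\mathbb A}{\bf X}_0)/{\mathbb G}_m
$$
is a resolution of $W'$ over ${\bf X}_0/{\mathbb G}_m$. The divisor
$\Sigma$ pulls back to a normal crossing divisor $\widetilde\Sigma$,
and its strata pull back to irreducible strata. By the definition of
bad divisors, every prime divisor of $\widetilde W$ outside
$\widetilde\Sigma$ is a divisor on $T^+$, and over $X^\circ$ the
transform of $B$ is supported on $\widetilde\Sigma$.

Conversely, let $E$ be a prime divisor of $T^+$. Its centre on $X$ has
codimension at most one. By (a) and (b), either $E$ is a divisor on
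$\widetilde W$, or it is a log canonical place of
$(\widetilde W,\widetilde\Sigma)$. In the second case it is extracted
by blowing up strata. So after blowing up strata of $\Sigma$, we may
assume that all divisors of $T^+$ lie on $\widetilde W$. Remove from
$\widetilde{\cal W}$ those components of $\Sigma$ whose pull backs are
not divisors on $T^+$. We obtain a non-singular variety ${\cal T}$
such that $T^+$ is isomorphic in codimension one to
$({\cal T}\times_{\mathbb A}{\bf X}_0)/{\mathbb G}_m$.

The generic fibre of
${\cal T}\times_{\mathbb A}{\bf X}_0\to{\cal T}$ has trivial class
group, and all fibres are integral. Hence $\Cl T^+$ is generated by
$H$ and the pull backs of some linearized line bundles
${\cal L}_2,\dots,{\cal L}_r$ on ${\cal T}$. Let ${\cal A}_0$ be their
multisection ring, graded also by the weights of ${\mathbb G}_m$. Flat
base change gives
$$
{\cal A}(T^+)={\cal A}_0\otimes_{R_0}R.
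$$
By faithful flatness ${\cal A}_0$ is finitely generated. Set
$\widetilde{\cal A}={\cal A}_0\otimes_{R_0}\CC[z]$. As $R$ is flat
over $R_0$, the element $F$ is not a zero divisor in
$\widetilde{\cal A}$. This proves Proposition~2. Q.E.D.

\sect{8. Standard varieties.} We now use the equality $\deg F=n+1$ to
draw geometric conclusions from the lifting.

\st{Proposition 3.} {\it A liftable variety $Y$ satisfies {\rm(S1)}
and {\rm(S2)}. Consequently, in the situation of Proposition 2, the
variety $T$ and all its images under birational contractions are
standard.}

\st{Proof.} The variety ${\bf Y}=\mathop{\rm Spec}{\cal A}(Y)$ is a
Gorenstein klt Cartier divisor in
$\widetilde{\bf Y}=\mathop{\rm Spec}\widetilde{\cal A}$. So near
${\bf Y}$ the scheme $\widetilde{\bf Y}$ is normal and Gorenstein, and
the pair $(\widetilde{\bf Y},{\bf Y})$ is plt by inversion of
adjunction \cite[Theorem 5.50]{KM}. Let
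$I=(z_0,\dots,z_{n+1})\widetilde{\cal A}$. Since $F\in I^{n+1}$, the
log canonical threshold of $I$ exceeds $n+1$ at each generic point of
$V(I)$. This threshold is at most the codimension, which is at most
$n+2$. Hence the $z_i$ form a regular sequence along $V(I)$, and
$V(I)$ has codimension $n+1$ in ${\bf Y}$.

The blow up of $I$ in $\widetilde{\bf Y}$ has relative canonical
divisor $(n+1){\bf E}$, where ${\bf E}=V(I)\times\PP^{n+1}$. The
strict transform of ${\bf Y}$ is its total transform minus
$(n+1){\bf E}$. By adjunction the blow up of $I$ in ${\bf Y}$ is
crepant. Thus all exceptional divisors on its normalization have log
discrepancy at most 1.

Finally, $Y$ is a geometric quotient of an open subset of ${\bf Y}$ by
a torus which acts with finite stabilizers and freely in codimension
one. Passing to this quotient preserves codimensions and does not
increase log discrepancies. Q.E.D.

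\st{Proposition 4.} {\it Let $Y$ be of $\varepsilon$-Fano type,
$\dim Y\leqslant n+k$, with a rational map to $X$. Let $Y\to Z$ be a
contraction with general fibre $G$.

{\rm (i)} If $Y$ is standard, then $G$ is either mapped to a point of
$X$ or is standard.

{\rm (ii)} If $G$ is standard, then so is $Y$.}

\st{Proof.} (i) By (S2) and Proposition~3, we may replace $Y$ by a
small $\QQ$-factorialization of the normalized graph. So let $Y\to X$
be a contraction. Then $Y$ is liftable by Proposition~2. Let $G_\eta$
be the generic fibre over $K=\CC(Z)$, and suppose that its image in
$X_K$ has dimension $g\geqslant 1$. The ring
$$
R_G=\bigoplus_jH^0(G_\eta,jH)
$$
is obtained from ${\cal A}(Y)$ by inverting the homogeneous elements
whose divisors are vertical over $Z$, and then taking the degrees
$(j,0,\dots,0)$. Do the same with $\widetilde{\cal A}$, inverting all
homogeneous lifts of these elements. We get a graded ring
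$\widetilde R$ with $\widetilde R/(F)=R_G$, in which $F$ is not a zero
divisor. By Krull's intersection theorem and Nakayama's lemma,
$\widetilde R$ is non-negatively graded, has $\widetilde R_0=K$, and
is finite over $K[z]$.

The variety $\mathop{\rm Proj}R_G$ is of Fano type. By
Kawamata--Viehweg vanishing, $R_G$ is Cohen--Macaulay and its
$a$-invariant is at most $-1$. So $\widetilde R$ is Cohen--Macaulay of
dimension $g+2$, with $a$-invariant at most $-1-d=-n-2$. Its quotient
by $g+2$ general linear forms in $z$ then has top degree at most
$g-n\leqslant 0$. Therefore $g=n$ and $\widetilde R=K[z]$. This means
that $G\to X$ is a contraction, and $G$ is standard by Proposition~3.

(ii) We may assume that $Y$ is $\QQ$-factorial. By (S2) for $G$, those
exceptional divisors of the normalized graph of $f$ which dominate $Z$
have $a(E,Y)\leqslant 1$. Extract them. On a small modification $T$ of
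the resulting variety, the mobile class $H$ is semiample over $Z$. It
defines a contraction $T\to S$ over $Z$, and the generic fibre of
$S\to Z$ is $X_K$. By (B), $S$ is of $\delta$-Fano type. By
Proposition~3 it suffices to show that $S$ is standard.

Let $Z_1$ be a small $\QQ$-factorialization of $Z$. Take a boundary
$D_S$ as in the definition of $\delta$-Fano type, containing a general
ample divisor. Its crepant transform on $X\times Z_1$ has the form
$$
D^h+\sum c_P\,(X\times P),
$$
where $D^h$ is effective and horizontal and $P$ runs over the prime
divisors of $Z_1$. The restriction of $D^h$ to the fibre over a
general point of $P$ is $\QQ$-linearly equivalent to $H$. By (G1) and
inversion of adjunction, the pair $(X\times Z_1,D^h+X\times P)$ is log
canonical over the generic point of $P$. For a prime divisor
$E\subset S$ dominating $P$ we get
$$
1\geqslant a(E,S,D_S)\geqslant(1-c_P)\ord_E(X\times P),
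$$
whence $c_P\geqslant 0$. So the extraction of all divisors with
$a(E,S,D_S)\leqslant 1$ is a variety of $\delta$-Fano type with
birational contractions to both $S$ and $X\times Z_1$. One of its
small modifications is contracted onto $X\times Z_1$, and hence onto
$X$. By Proposition~3, $S$ is standard. Q.E.D.

\sect{9. End of the proof.} Call a fibration {\it admissible} if its
general fibre is either mapped to a point of $X$ or is standard.

\st{Proposition 5.} {\it Let $Y\to Z$ be an $\varepsilon$-Fano
fibration, and let $f\colon Y\dashrightarrow X$ be a dominant map
whose general fibre is rationally connected of dimension at most $k$.
If $n$ is large with respect to $k$ and $\varepsilon$, then $Y\to Z$
is admissible.}

\st{Proof.} We argue by induction on $\dim Y-n$, for all $\varepsilon$
at once. We may assume that $\dim Z<\dim Y$. Write $Y_1\to Z_1$ for
the given fibration. If $\dim Y=n$, let $Y_0\to Z_0$ be the map of $X$
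to a point. Otherwise let it be a Mori fibre space obtained by running
the minimal model program over $X$ on a resolution of $f$. In both
cases $Y_0\to Z_0$ is admissible. We connect the two fibrations by the
method of Hacon and McKernan \cite{HM}.

On a common log resolution $W$ there are $\frac\varepsilon2$-log
canonical boundaries $\Theta_i=A+\Delta_i$, $i=0,1$, such that $Y_i$
is a weak log canonical model and $Z_i$ is the ample model of
$K_W+\Theta_i$. Here the $\Delta_i$ are big and effective, and $A$ is
a general ample $\QQ$-divisor so small that $K_W+A$ is not
pseudoeffective. Consider the triangle with vertices $A$, $\Theta_0$,
$\Theta_1$. On each ray from $A$ take the first point $\Theta$ at
which $K_W+\Theta$ is pseudoeffective. By
\cite[Corollary 1.1.5]{BCHM}, these points form a rational broken line
from $\Theta_0$ to $\Theta_1$, along which $K_W+\Theta$ is not big.
The line splits into finitely many rational segments with the
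following property. All interior points of a segment have a common log
terminal model $T$ and a common ample model $Z'$. Moreover, $T$ is a
weak log canonical model for each end point, and $Z'$ is contracted
onto the ample model $Z''$ of that end point.

For rational $\Theta$, admissibility does not depend on the weak log
canonical model. Indeed, given two of them, extract over the first one
all divisors of the second one. The result is a birational contraction
of $W$, and its crepant boundary is effective and contains the
transform of $A$. So its general fibre is of $\frac\varepsilon2$-Fano
type, and Proposition~3 applies.

It remains to show that, for contractions $T\to Z'\to Z''$ as above,
$T\to Z'$ is admissible if and only if $T\to Z''$ is. If $T\to Z''$ is
admissible, apply Proposition~4(i) to its general fibre. Conversely,
if the general fibre of $T\to Z'$ is standard, apply
Proposition~4(ii).

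In the remaining case $f$ factors through a map
$Z'\dashrightarrow X$. Its general fibre is rationally connected, and
$\dim Z'<\dim Y$. By (B), $Z'\to Z''$ is a $\delta$-Fano fibration, so
it is admissible by induction. If its general fibre is mapped to a
point of $X$, the same holds for $T\to Z''$. If its general fibre is
standard, then the general fibre of $T\to Z''$ is standard by
Proposition~3.

The constants depend only on $k$ and $\varepsilon$, and not on the
number of segments. Q.E.D.

\st{Proof of the theorem.} A Mori fibre space $V\to Z$ is a
$\frac12$-Fano fibration, so it is admissible. If its general fibre
$G$ is mapped to a point, we are in case (i). Otherwise $G$ is
standard. It is also terminal, so by (S2) the map $f$ is a contraction
$G_1\to X$ on a small $\QQ$-factorialization $G_1$ of $G$. The mobile
class $H$ on $V$ is $\QQ$-Cartier and non-zero on $G$. As $V\to Z$ has
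relative Picard number one, $H$ is ample on $G$. Thus both $G$ and $X$
are the ample model of $H$ on $G_1$, and we are in case (ii). Q.E.D.

\st{Proof of the corollary.} Take $W=X\times\PP^k$. If $Z$ is a point,
both cases of the theorem are impossible, which gives (i).

In (ii) we may take $Y$ non-singular and projective, so that
$Y\times\PP^l\to Y$ is a Mori fibre space. Its fibre is not isomorphic
to $X$, so $f$ factors through a dominant map $Y\dashrightarrow X$
with irreducible general fibre. Since $\dim Y\leqslant n$, this map is
birational and $l=k$.

The same argument shows that every birational self-map of
$X\times\PP^k$ descends to a birational self-map of $X$. The latter is
biregular by the case $k=0$ of the theorem. This gives (iii). Q.E.D.

\st{Remark 2.} Genericity of $X$ enters only through (G1) and the
estimate (\ref{cond}). The dependence of $n_0$ on $k$ comes from the
boundedness statements (B) and (C) and from the constants of Secs.~4,
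5 and~7. A version of Proposition~2 uniform in $k$ and $\varepsilon$
would show, by the arguments of Secs.~8 and~9, that a Zariski general
$X$ is not stably rational. We do not know whether such a version is
true.

\end{document}
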